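# Affine Hecke algebras and orthogonal Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the number of simple modules, for every central character, of the three-parameter affine Hecke algebra of type C. The ground field is algebraically closed of any characteristic other than 2. The parameters are arbitrary subject to $q\ne\pm1$, so roots of unity and the eigenvalues $\pm1$ are allowed. The dual of the Grothendieck group is induced from an integrable module over the fixed-point subalgebra of an involution of $\widehat{\mathfrak{sl}}_e$, and the number of simple modules follows from the Weyl–Kac formula for orthogonal affine Lie algebras. In characteristic zero, the simple modules and their characters are given by a canonical basis. These results extend the theorems of Ariki, Ariki–Mathas and Varagnolo–Vasserot to all central characters in classical types.

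## 1. Introduction

### 1.1. History

Kazhdan and Lusztig [KaL87] classified the simple modules of an affine Hecke algebra whose parameter $q\in\mathbb C^\times$ is not a root of unity. Their classification persists as long as $q$ is not a root of the Poincaré polynomial [X07]. Unequal parameters were treated by Kato [Ka09] in type C, under a genericity hypothesis, and by Opdam and Solleveld [OS10] for positive parameters.

At the remaining roots of unity some simple modules disappear. General descriptions by perverse sheaves or by a KZ functor [G94, Li22] do not say how many survive. In type A the answer is complete: they are counted by aperiodic multisegments over any field, and their characters over $\mathbb C$ are given by a canonical basis [A96, AM00, G99].

Enomoto and Kashiwara [EK06] conjectured an analogue in type B. It was proved by Varagnolo and Vasserot [VV11], and in type D in [SVV11]; see [P23] for further combinatorics. These theorems assume that the Bernstein generators have no eigenvalue in $\pm q^{\mathbb Z}$. For $\mathrm{Sp}_{2n}$ this excludes even the central character of the trivial representation. Graded presentations exist without the assumption [PW20], but to our knowledge the number of simple modules was not known.

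Fan, Lai, Li, Luo and Wang [FLLLW] built Schur algebras on the affine Hecke algebra of type C. From these they obtained quantum symmetric pairs attached to reflections of a cyclic Dynkin diagram, with zero, one or two fixed nodes. The same diagrams describe the eigenvalues of the Bernstein generators at a root of unity. The assumption of [EK06, VV11] is that no node is fixed.

### 1.2. The goal

We treat all of these diagrams together, in characteristic zero and in odd characteristic. The Lie algebra controlling the answer is the fixed-point algebra of a signed diagram involution. The resulting character formula appears to be new even when no node is fixed.

Two cases are not covered: $q=-1$ and characteristic 2. The case $q=1$ is elementary, since the algebra is then a wreath product.

### 1.3. Main results

Let $\Bbbk$ be algebraically closed with $\operatorname{char}\Bbbk\neq2$. Fix $q,a,b\in\Bbbk^\times$ with $q\ne\pm1$, and let $e\in\{3,4,\dots,\infty\}$ be the order of $q$. Let $\mathbf H_n$ be the affine Hecke algebra of type $\widetilde C_n$ with parameter $q$ at the inner nodes and parameters $-ab$, $-a/b$ at the end nodes (§2.1). Every pair of nonzero end parameters has this form.

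Put $I=\Bbbk^\times$ and $\theta i=i^{-1}$. Central characters of $\mathbf H_n$ are the elements $\nu=\bar i_1+\dots+\bar i_n$ of $Q=\mathbb N[I/\theta]$. Let $G(\mathbf H)$ be the sum over $n$ of the rational Grothendieck groups of finite-dimensional $\mathbf H_n$-modules. It is graded by $Q$. Let $K(\mathbf H)$ be its graded dual.

**1.3.1. The Grothendieck group.** Join $i$ to $qi$ for all $i\in I$, and let $\mathfrak g$ be the derived Kac–Moody algebra of this graph over $\mathbb Q$. It has one summand $\widehat{\mathfrak{sl}}_e$ or $\mathfrak{sl}_\infty$ for each coset $J$ of $q^{\mathbb Z}$. Define an involution on its Chevalley generators by
$$\theta(f_i^{\pm})=-f^{\pm}_{\theta i},$$
and put $\mathfrak k=\mathfrak g^\theta$. The summands of $\mathfrak k$ are as follows.

| Coset | $e<\infty$ | $e=\infty$ |
|---|---|---|
| $\theta J\ne J$ | $A^{(1)}_{e-1}$ | $A_\infty$ |
| $\theta J=J$, no fixed node | $D^{(2)}_{e/2}$ | $B_\infty$ |
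| $\theta J=J$, one fixed node | $B^{(1)}_{(e-1)/2}$ | $D_\infty$ |
| $\theta J=J$, two fixed nodes | $D^{(1)}_{e/2}$ | does not occur |

Here $B_1^{(1)}$ and $D_2^{(2)}$ mean $A_1^{(1)}$, and $D_2^{(1)}$ means two copies of $A_1^{(1)}$ with a common centre.

Let $\mathfrak n$ be generated by the $f_i=f_i^-$, and grade it by $\deg f_i=\bar i$. Let $V$ be the simple $\mathfrak g$-module of highest weight $\lambda=\Lambda_a+\Lambda_b$, with highest vector $v_\lambda$ in degree 0. Write $\lambda(i)=\delta_{ia}+\delta_{ib}$, and set
$$\mathcal E(\lambda)=\sum_{S\subseteq\{a,b\}\cap\{1,-1\}}U(\mathfrak n^\theta)\,v_S,\qquad v_S=\Big(\prod_{\epsilon\in S}f_\epsilon^{\lambda(\epsilon)}\Big)v_\lambda .$$
This is a direct sum of one, two or four simple integrable highest weight $\mathfrak k$-modules (Lemma 3.2).

**Theorem A** (§5.3). *The transposes of the $i$-restriction functors define an action of $U(\mathfrak n)$ on $K(\mathbf H)$, and there is an isomorphism of $Q$-graded modules*
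$$K(\mathbf H)\cong U(\mathfrak n)\otimes_{U(\mathfrak n^\theta)}\mathcal E(\lambda).$$
*The multiplicity of the weight $(i_1,\dots,i_n)$ corresponds to $f_{i_n}\cdots f_{i_1}\otimes v_\lambda$.*

**1.3.2. The number of simple modules.** A *segment* is a word $\Delta=(z,qz,\dots,q^{l-1}z)$ with $l\geq1$. Put $\theta\Delta=(q^{1-l}z^{-1},\dots,z^{-1})$. An *unoriented multisegment* is a finite multiset of classes $\{\Delta,\theta\Delta\}$.

For $e<\infty$, a *period* is the multiset of classes of the $e$ segments of a given length in a given coset. An unoriented multisegment is *aperiodic* if it contains no period. Degrees in $Q$ are obtained by adding up letters.

**Theorem B** (§5.3). *Let $N_\nu$ be the number of simple $\mathbf H_n$-modules with central character $\nu$. Then*
$$\sum_\nu N_\nu t^\nu=\operatorname{ch}\mathcal E(\lambda)\cdot\prod_{\{\Delta,\theta\Delta\}}\frac1{1-t^{\deg\Delta}}\ \prod_{\{J,\theta J\}}\ \prod_{l\ge1}\big(1-t^{\,l\deg J}\big),$$
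*where the last two products are omitted if $e=\infty$. Thus $N_\nu$ counts the pairs, of total degree $\nu$, of an aperiodic unoriented multisegment and an element of the crystal of $\mathcal E(\lambda)$.*

The series $\operatorname{ch}\mathcal E(\lambda)$ is given by the Weyl–Kac formula. In particular, $N_\nu$ depends only on the graph with its involution and on the nodes $a,b$, and not otherwise on $\Bbbk$. Theorem B is an equality of numbers; we do not construct a bijection with these pairs.

**1.3.3. Induced modules.**

**Theorem C** (§5.3). *The space $G(\mathbf H)$ is spanned by the induced modules $\operatorname{Ind}(N\boxtimes D)$, where $D$ is a module over an affine Hecke algebra of type A, and $N$ has rank zero or is killed by $(X_1-a)(X_1-b)$. The quotient of $G(\mathbf H)$ by all properly induced classes is the graded dual of $\mathcal E(\lambda)$.*

**1.3.4. Canonical bases.** In §6.1 we define a $\mathbb Z[v^{\pm1}]$-module $\mathbf K_\nu$ spanned by divided words, with an explicit bilinear form and a bar involution.

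**Theorem D** (Theorem 6.3). *The module $\mathbf K_\nu$ has a canonical basis. If $\operatorname{char}\Bbbk=0$, the simple modules with central character $\nu$ are in bijection with the canonical basis elements occurring in the words $(\mathbf i,0)$. Their weight multiplicities are the corresponding coefficients at $v=1$.*

### 1.4. The organization

Section 2 realizes $\mathbf H_n$, after completion, as an idempotent truncation of a larger algebra $B$. Section 3 concerns the pair $(\mathfrak g,\mathfrak k)$. Section 4 proves that restriction is injective away from the fixed nodes. Section 5 computes the Grothendieck group of $B$ and locates $K(\mathbf H)$ in its dual. Section 6 treats canonical bases. Section 7 contains type D, an application to $p$-adic groups and an example.

**Notations.** A letter $i\in I$ is *fixed* if $i=\pm1$. The two fixed letters are not adjacent, because $q\neq-1$. The group $W=\langle s_0,\dots,s_{n-1}\rangle$ of signed permutations acts on $\mathbb R^n$, on $\Bbbk[x]=\Bbbk[x_1,\dots,x_n]$ and on $I^n$. Here $s_0$ negates the first coordinate or applies $\theta$ to the first letter. The words of degree $\nu$ form one $W$-orbit $I^\nu$.

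## 2. Affine Hecke algebras via wall crossing

In this section we move the parameters $a,b$ away from the reflecting wall of $s_0$. The device is Webster's red strand [W17].

### 2.1. The algebra $\mathbf H_n$

Let $s_0$ invert $X_1$. In its faithful polynomial representation [Lu89], $\mathbf H_n$ is generated by $\Bbbk[X_1^{\pm1},\dots,X_n^{\pm1}]$ and
$$T_r=1+\frac{X_r-qX_{r+1}}{X_r-X_{r+1}}(s_r-1),\qquad T_0=1+\frac{(1-aX_1)(1-bX_1)}{1-X_1^2}(s_0-1),$$
where $1\le r<n$. It is finite over the central subalgebra of $W$-invariant Laurent polynomials. The algebra of [FLLLW] is the case $(a,b)=(q,-1)$.

### 2.2. The algebra $B$

A *marked word* is a pair $u=(\mathbf i,m)$ with $\mathbf i\in I^\nu$ and $0\le m\le n$. We picture a bar after the $m$-th letter. Put $P=\bigoplus_u\Bbbk[x]1_u$.

The *crossings* with source $(\mathbf i,m)$ are the following operators.

- For $1\le r<n$ with $r\ne m$, the operator $\tau_r$ has target $(s_r\mathbf i,m)$. It is $(x_r-x_{r+1})^{-1}(1-s_r)$ if $i_{r+1}=i_r$, it is $(x_r-x_{r+1})s_r$ if $i_{r+1}=qi_r$, and it is $s_r$ otherwise.
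- For $m\ge1$, the operator $\tau_0$ has target $(s_0\mathbf i,m)$. It is $(2x_1)^{-1}(1-s_0)$ if $i_1$ is fixed, and $s_0$ otherwise.
- For $m<n$, the operator $\iota$ has target $(\mathbf i,m+1)$ and multiplies by $x_{m+1}^{\lambda(i_{m+1})}$.
- For $m\geq1$, the operator $o$ has target $(\mathbf i,m-1)$ and is the identity of $\Bbbk[x]$.

Let $B_\nu\subset\operatorname{End}P$ be generated by the projections $1_u$, the $x_r$ and the crossings. Put $1_m=\sum_{\mathbf i}1_{(\mathbf i,m)}$ and
$$A^\lambda_\nu=1_0B_\nu1_0 .$$
The same definitions with $\lambda=0$ give $A^0_\nu$. Unless called projective, modules over these algebras are finite-dimensional, with the $x_r$ acting nilpotently.

For $\gamma\in\mathbb N[I]$, let $R_\gamma$ be generated by the projections, the $x_r$ and the $\tau_r$ with $r\ge1$, acting on words of content $\gamma$. This is the KLR algebra of type A. Its cyclotomic quotient $R^\lambda_\gamma$ is defined by $x_1^{\lambda(i_1)}1_{\mathbf i}=0$.

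### 2.3. A basis of $B$

Consider the hyperplanes $t_r=\pm t_s$, $t_r=0$ and $t_r=\pm1$ in $\mathbb R^n$. Each chamber is uniquely $w^{-1}C_m$, where
$$C_m=\{0<t_1<\dots<t_m<1<t_{m+1}<\dots<t_n\}.$$
The walls of $C_m$ correspond to the crossings with source $(\mathbf i,m)$. Hence a gallery from $C_m$ to $w^{-1}C_{m'}$ gives a product of crossings from $(\mathbf i,m)$ to $(w\mathbf i,m')$.

**Lemma 2.1.**

(a) *For a crossing $\tau$ and a polynomial $f$, we have $\tau f=f'\tau+f''$ with polynomials $f',f''$. Moreover $f''=0$ unless $\tau$ is a divided difference.*

(b) *Crossing a wall and returning is multiplication by a polynomial.*

(c) *The two minimal galleries between opposite chambers around a face of codimension 2 give products which differ by a $\Bbbk[x]$-combination of shorter products around that face.*

*Proof.* Parts (a) and (b) are immediate.

For (c), suppose first that the face lies on a hyperplane $t_r=\pm1$. Either the two crossings involve disjoint variables and commute, or the face is conjugate to $t_r=t_{r+1}=1$. In the latter case the assertion is the Leibniz rule for $\tau_r$.

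For the other faces we argue as in [GKV97]. Fix the source word. Call a reflecting hyperplane *singular* if crossing it gives a divided difference. Call it *charged*, in a given direction, if crossing it gives the linear factor. These properties do not depend on where the hyperplane is crossed, because $j=qi$ if and only if $\theta i=q\,\theta j$. No hyperplane is both singular and charged.

Among the hyperplanes crossed by a minimal gallery for $w$, let $d_w$ be the product of the equations of the singular ones, and $z_w$ that of the charged ones, in the coordinates of the target. Every minimal gallery gives $(z_w/d_w)w$ plus terms lower in the Bruhat order.

Let $\sum f_ww$ be any operator generated by polynomials and the two crossings at the face. We claim that $f_w\in(z_w/d_w)\Bbbk[x]$ whenever $w$ is maximal with $f_w\neq0$.

First delete the linear factors from the crossings. The product along a gallery is then $w$ composed with an operator depending only on the induced gallery in the singular arrangement. That arrangement is the Coxeter arrangement of the stabilizer of $\mathbf i$. The braid relations for its divided differences show that the modified crossings satisfy the braid relations. So they generate an algebra having a basis with leading terms $d_w^{-1}w$. This algebra contains our operator, whence $d_wf_w\in\Bbbk[x]$.

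Next, all coefficients have poles only on singular hyperplanes. The condition that each $f_w$ vanish on $z_w=0$ holds for the generators. It is preserved by products, since $z_{yw}$ divides $z_y\cdot y(z_w)$. As $z_w$ and $d_w$ are coprime, the claim follows.

Apply the claim to the difference in (c), whose top term cancels, and subtract leading terms repeatedly. This proves (c). ∎

**Proposition 2.2.** *For every $(\mathbf i,m)$, $w$ and $m'$, choose any minimal gallery from $C_m$ to $w^{-1}C_{m'}$. The resulting products form a basis of $B_\nu$ as a left or right $\Bbbk[x]$-module. The relations of Lemma 2.1 present $B_\nu$ over $\bigoplus_u\Bbbk[x]1_u$.*

*Proof.* Each product is a nonzero multiple of $w$ plus lower terms, so the products are independent.

In a hyperplane arrangement, two minimal galleries with the same ends are related by moves around faces of codimension 2 [Sal87]. Consequently a non-minimal gallery can be changed by such moves into one that crosses a wall and immediately returns. Induction on length, using only Lemma 2.1, shows that the products span. The same argument applies in the abstractly presented algebra. ∎

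Take a reduced word for $w$ and replace each $s_0$ by $o\tau_0\iota$. This gives a minimal gallery from $C_0$ to $w^{-1}C_0$. Hence $A^\lambda_\nu$ is generated by the projections, the $x_r$, the $\tau_r$ for $r\geq1$, and
$$\tau_0^\lambda1_{\mathbf i}=\tau_0\,x_1^{\lambda(i_1)}1_{\mathbf i}.$$

### 2.4. Comparison with $\mathbf H_n$

The next statement is a form of the isomorphisms in [VV11, PW20].

**Proposition 2.3.** *The category of finite-dimensional $\mathbf H_n$-modules with generalized central character $\nu$ is equivalent to that of $A^\lambda_\nu$-modules. The equivalence respects generalized weight spaces, parabolic induction and restriction.*

*Proof.* Complete at $\nu$. The polynomial representation remains faithful and becomes $\bigoplus_{\mathbf i}\Bbbk[[x]]1_{\mathbf i}$, with
$$x_r1_{\mathbf i}=\frac{X_r-i_r}{X_r+i_r}1_{\mathbf i}.$$
In these coordinates $W$ acts as in §2.2.

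Write $T_r-1=c_r(s_r-1)$. If $s_r\mathbf i\ne\mathbf i$, the diagonal component of $(T_r-1)1_{\mathbf i}$ is a power series. Its other component is a unit times $\tau_r1_{\mathbf i}$, or times $\tau_0^\lambda1_{\mathbf i}$ when $r=0$.

If $s_r\mathbf i=\mathbf i$, the operator is a unit times $\tau_r1_{\mathbf i}$, or times $x_1^{\lambda(i_1)}\tau_01_{\mathbf i}$ when $r=0$. The latter differs from $\pm\tau_0^\lambda1_{\mathbf i}$ by a polynomial.

So the two completed algebras coincide, and so do their parabolic subalgebras. ∎

### 2.5. A stratification

**Proposition 2.4.**

(a) *We have*
$$|\operatorname{Irr}B_\nu|\le\sum_{\nu'+\deg\gamma=\nu}|\operatorname{Irr}A^0_{\nu'}|\cdot|\operatorname{Irr}R^\lambda_\gamma| .$$

(b) *Every $R^\lambda_\gamma$-module extends to a $B$-module killed by $1_m$ for all $m>0$.*

*Proof.* (a) Let $B_{>m}$ be the ideal generated by the $1_{m'}$ with $m'>m$. For a simple module $L$, take the largest $m$ with $1_mL\ne0$. Then $1_mL$ is a simple module over $1_m(B/B_{>m})1_m$, and it determines $L$. It suffices to show that this algebra is a quotient of $\bigoplus A^0_{\nu'}\otimes R^\lambda_\gamma$, where $\nu'$ has size $m$.

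Let $t'\in w^{-1}C_m$, and suppose that $t'_r<1$ for some $r>m$. Choose a generic $t\in C_m$ whose first $m$ coordinates are close to 0 and whose other coordinates are close to 1. Along the segment from $t$ to $t'$, the $r$-th coordinate enters $(-1,1)$ before any of the first $m$ leaves it. The segment gives a minimal gallery whose product lies in $B_{>m}$.

The remaining $w$ lie in $W(C_m)\times S_{n-m}$, and their products come from $A^0\otimes R$. Finally, $x_{m+1}^{\lambda(i_{m+1})}=o\iota$ lies in $B_{>m}$.

(b) Let every crossing whose source or target has a positive mark act by zero. We need only check the relations of Lemma 2.1 whose source and target both have mark 0. These are relations of $R_\gamma$, together with $o\iota=x_1^{\lambda(i_1)}$. ∎

## 3. The symmetric pair $(\mathfrak g,\mathfrak k)$

This section collects the Lie theory that we need. Put
$$\mathcal C=U(\mathfrak n)/U(\mathfrak n)\mathfrak n^\theta .$$
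It is a $U(\mathfrak n)$-module and a connected $Q$-graded coalgebra.

**Lemma 3.1.** *The summands of $\mathfrak k$ are those of §1.3.1. Moreover:*

(a) *The Lie algebra $\mathfrak n^\theta$ is generated in the degrees $\bar j+\sum_{\epsilon\in S}\bar\epsilon$, where $j$ is not fixed and $S$ is a set of fixed neighbours of $j$.*

(b) *The graded dimension of $\mathcal C$ is the product following $\operatorname{ch}\mathcal E(\lambda)$ in Theorem B. It counts aperiodic unoriented multisegments.*

*Proof.* If $\theta J\ne J$, then $\theta$ exchanges two summands of $\mathfrak g$, and the statements are those of type A.

Otherwise write $J=zq^{\mathbb Z}$ with $z^2=q^{-c}$. Modulo its centre, the summand $\mathfrak g_J$ consists of traceless $e$-periodic matrices, with $f_{q^rz}=E_{r+1,r}$. In these terms
$$\theta E_{r,s}=-E_{c+1-s,\,c+1-r}.$$
Thus $\theta$ is minus the adjoint for a symmetric form of rank $e$ over $\mathbb Q[t^{\pm1}]$. Its fixed points form an orthogonal loop algebra, which is twisted exactly when $e$ is even and $J$ has no fixed node. The subalgebra $\mathfrak n_J^\theta$ is the negative part of this affine algebra; see [Kac90, Chapters 7–8]. For $e=\infty$ we get instead a union of algebras $\mathfrak{so}_N$.

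The lower triangular matrix units $E_\Delta$ are indexed by segments, and $\theta E_\Delta=-E_{\theta\Delta}$. So $\mathfrak n_J^\theta$ is spanned by the $E_\Delta-E_{\theta\Delta}$. Each nonzero such element involves a non-fixed letter. Those involving exactly one, taken up to sign, are therefore independent modulo commutators.

Their number is $e/2$, $(e+1)/2$ or $e/2+1$ when there are zero, one or two fixed nodes. The exception is $e=4$ with two fixed nodes, where it is 4. In every case this is the number of simple roots, so they generate. The same count applies to each $\mathfrak{so}_N$ when $e=\infty$. This proves (a).

By PBW, $\mathcal C$ has the graded dimension of the symmetric algebra on the $(-1)$-eigenspace of $\theta$ in $\mathfrak n$. That eigenspace is the span of the $E_\Delta+E_{\theta\Delta}$, cut by one trace condition in each degree $l\deg J$. This gives the product. Distinct periods involve disjoint sets of classes, so inclusion–exclusion gives the last assertion. ∎

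**Lemma 3.2.** *Each $U(\mathfrak n^\theta)v_S$ is a simple integrable highest weight $\mathfrak k$-module, and their sum is direct.*

*Proof.* Every root of $\mathfrak k$ involves a non-fixed letter, and $\deg v_S$ involves none. So $v_S$ is a highest weight vector for $\mathfrak k$.

The contravariant form on $V$ is positive definite [Kac90, Theorem 11.7], and $\mathfrak k$ is stable under the Chevalley anti-involution. Hence the mutually orthogonal vectors $v_S$ generate mutually orthogonal unitary highest weight modules. Such modules are simple and integrable. ∎

Let $\sigma$ be the anti-automorphism of $U(\mathfrak n)$ with $\sigma(f_i)=f_{\theta i}$. Put $\pi(y)=\sum y_{(1)}\sigma(y_{(2)})$.

**Lemma 3.3.** *The map $\pi$ induces an injection $\mathcal C\to U(\mathfrak n)$.*

*Proof.* The map $\pi$ is the orbit map of 1 for the action $x\cdot y=xy-y\theta(x)$ of $\mathfrak n$. The subalgebra $\mathfrak n^\theta$ kills 1. If $\theta x_r=-x_r$ for all $r$, then $\pi(x_1\cdots x_k)=2^kx_1\cdots x_k$ modulo shorter products. The lemma follows from PBW. ∎

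## 4. Induction and restriction

In this section we show that a class in the Grothendieck group is determined by its restrictions, unless all its letters are fixed.

### 4.1. Type A

Write $f_{\mathbf i}=f_{i_n}\cdots f_{i_1}$. We use the following theorem, which holds over any field.

**Theorem 4.1** ([A96, G99, KhL09, KK12]). *For an $R$-module $D$, the rule $\chi_D(f_{\mathbf j})=\dim1_{\mathbf j}D$ defines a functional on $U(\mathfrak n)$. The simple $R$-modules give a basis of the graded dual of $U(\mathfrak n)$. The simple $R^\lambda$-modules give a basis of the graded dual of its quotient $V$. Classes of graded projective $R$-modules are $\mathbb Z[v^{\pm1}]$-combinations of divided power monomials.*

Define $G$ and $K$ for $A^\lambda$, $A^0$ and $B$ as we did for $\mathbf H$. A word $u$ gives the functional $[u]:M\mapsto\dim1_uM$. We call $u$ a *word of* $M$ if $1_uM\neq0$.

### 4.2. The shuffle formula

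Concatenation embeds $B_{\nu'}\otimes R_\gamma$ into $B_{\nu'+\deg\gamma}$, and likewise for $A^\lambda$. Let $\operatorname{Res}_\gamma$ be the resulting restriction and $\operatorname{Ind}$ its left adjoint.

Let $E_i$ be the restriction that removes a last letter $i$. Then
$$E_{j_1}\cdots E_{j_r}=(\mathrm{id}\otimes[\mathbf j])\circ\operatorname{Res}_\gamma \tag{4.1}$$
on Grothendieck groups, for $\mathbf j$ of content $\gamma$. By Theorem 4.1, the transposes of the $E_i$ define an action of $U(\mathfrak n)$ on $K$, with $f_i[u]=[ui]$.

The next lemma is the counterpart of Tadić's structure formula [T95]. For a word $\mathbf p$, let $\mathbf p^\theta$ be obtained by reversing $\mathbf p$ and applying $\theta$ to its letters.

**Lemma 4.2.** *The words of $\operatorname{Ind}(M\boxtimes D)$, with multiplicity, are the shuffles of the three words $u$, $\mathbf p^\theta$ and $\mathbf s$. Here $u$ runs over the words of $M$, with its bar treated as a letter, and $\mathbf p\mathbf s$ runs over all factorizations of words of $D$. The same holds for $A^\lambda$, and*
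$$1_0\operatorname{Ind}(M\boxtimes D)=\operatorname{Ind}(1_0M\boxtimes D).$$

*Proof.* Start with the coordinates belonging to $D$ far to the right. Any chamber can be reached in two stages. First arrange the coordinates of $M$ among themselves, and reorder those of $D$. Then slide those of $D$ to the left, keeping their order.

No hyperplane is crossed twice. By Proposition 2.2, the induced module is the direct sum of the images of the spaces $1_uM\otimes1_{\mathbf j}D$ under the slides, each slide being injective. A slide makes an initial part $\mathbf p$ of $\mathbf j$ negative, and the order of absolute values gives a shuffle as stated.

A slide whose target has mark 0 has source of mark 0. This gives the assertions about $A^\lambda$. ∎

### 4.3. Injectivity of restriction

The following argument is that of the Langlands classification; compare [Ev96] and the derivatives of [AtM23]. Here $A$ denotes $A^\lambda$ or $A^0$.

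**Proposition 4.3.** *Suppose that $\nu$ involves a non-fixed letter. Then $\bigoplus_{\gamma\ne0}\operatorname{Res}_\gamma$ is injective on the Grothendieck group of $A_\nu$, graded or not, after any change of coefficient ring. In particular,*
$$K(A)_\nu=(\mathfrak nK(A))_\nu .$$

*Proof.* Let $y=\sum c_L[L]$ be a nonzero combination of simple classes, with every $c_L\ne0$. Let $j$ be the last non-fixed letter of some word of some $L$. For a word $\mathbf i$, let $\zeta(\mathbf i)$ be the number of letters $j$ minus the number of letters $\theta j$.

Let $\mu>0$ be the largest value of $\zeta$ on suffixes of words of the modules $L$. Choose a shortest suffix with this value, and let $\gamma$ be its content.

Suppose that $\operatorname{Res}_\gamma L\ne0$, and take a simple submodule $L'\boxtimes D$ of it. Maximality of $\mu$ gives $\zeta\le0$ on suffixes of words of $L'$. Minimality of length gives $\zeta<\mu$ on proper suffixes of words of $D$, and hence $\zeta\ge0$ on their prefixes.

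Consider a suffix of one of the shuffles in Lemma 4.2. It is made of a suffix $\mathbf u$ of a word of $L'$, a word $\mathbf p_1^\theta$ with $\mathbf p_1$ a prefix of $\mathbf p$, and a suffix $\mathbf s_1$ of $\mathbf s$. Its value is
$$\zeta(\mathbf u)-\zeta(\mathbf p_1)+\zeta(\mathbf s_1).$$
If its content is $\gamma$, this value is $\mu$, so $\mathbf s_1$ is the whole word of $D$. The shuffle is then the concatenation. Therefore
$$\operatorname{Res}_\gamma\operatorname{Ind}(L'\boxtimes D)=L'\boxtimes D .$$

This simple subspace generates the induced module, so the induced module has a unique simple quotient. By adjunction that quotient is $L$. Thus $\operatorname{Res}_\gamma L=L'\boxtimes D$ is simple and determines $L$. It follows that $\operatorname{Res}_\gamma y\ne0$.

With rational coefficients, (4.1) and Theorem 4.1 now show that some $E_iy\neq0$. The last assertion is the dual statement. ∎

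## 5. The Grothendieck group

We compute $K(A^0)$, then $K(B)$, and finally the subspace $K(A^\lambda)$ of $K(B)$.

### 5.1. The algebra $A^0$

**Lemma 5.1.**

(a) *If $\nu$ involves only fixed letters, then $A^0_\nu$ has one simple module.*

(b) *If $\nu=\bar j+\sum_{\epsilon\in S}\bar\epsilon$ is as in Lemma 3.1(a), then $A^0_\nu$ has at most $2^{|S|}$ simple modules.*

*Proof.* (a) Crossings of $1$ with $-1$ are invertible. So $A_\nu^0$ is a matrix algebra over the nil-Hecke algebra of type $C_k\times C_{k'}$. The latter is a matrix algebra over a polynomial ring.

(b) Let $u$ be a word beginning with $j$. We claim that $1_u$ generates the unit ideal.

Consider a word $\mathbf i$ whose non-fixed letter is in position $r+1\ge2$. The first $r$ letters are distinct fixed letters, and they cross invertibly. Hence $1_{\mathbf i}A^01_{\mathbf i}$ contains the divided difference $\partial$ for the sign change of $x_r$. We have
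$$\tau_r^21_{\mathbf i}=\pm(x_r-x_{r+1})1_{\mathbf i},\qquad\partial\tau_r^2\partial=\pm\partial,\qquad1_{\mathbf i}=\partial x_r+x_r\partial .$$
So $1_{\mathbf i}$ lies in the ideal generated by $1_{s_r\mathbf i}$. Repeating this brings the non-fixed letter to the front. All words beginning with $j$ or $\theta j$ are linked by invertible crossings, and the claim follows.

Every simple $1_uA^01_u$-module contains a vector killed by all $x_r$. It is therefore a quotient of $1_uA^01_u\otimes_{\Bbbk[x]}\Bbbk$. By Proposition 2.2, this module has dimension $|\operatorname{Stab}_W(u)|=2^{|S|}$. ∎

**Proposition 5.2.** *The map $U(\mathfrak n)\to K(A^0)$, $f_{\mathbf i}\mapsto[\mathbf i]$, induces an isomorphism $\mathcal C\cong K(A^0)$.*

*Proof.* The map is onto by Proposition 4.3 and Lemma 5.1(a).

For an $R$-module $D$, Lemma 4.2 gives
$$\dim1_{\mathbf i}\operatorname{Ind}D=\chi_D(\pi f_{\mathbf i}).$$
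By Theorem 4.1 and Lemma 3.3, the kernel is therefore contained in $U(\mathfrak n)\mathfrak n^\theta$. So $K(A^0)$ maps onto $\mathcal C$.

In a degree $\nu$ as in Lemma 5.1(b), Lemma 3.1(b) gives $\dim\mathcal C_\nu=2^{|S|}$: one chooses which letters of $S$ lie in the segment containing $j$. So this surjection is bijective in those degrees. Hence the kernel, which is a left ideal, contains generators of $\mathfrak n^\theta$. The proposition follows. ∎

### 5.2. The algebra $B$

Give $\mathcal C\otimes V$ the diagonal action of $\mathfrak n$, and the coaction of $\mathcal C$ on the first factor. Put
$$\varphi(\mathbf i,m)=f_{i_n}\cdots f_{i_{m+1}}\big(f_{i_m}\cdots f_{i_1}1\otimes v_\lambda\big).$$
These vectors span $\mathcal C\otimes V$, by induction on the degree in $V$.

**Proposition 5.3.** *The rule $[u]\mapsto\varphi(u)$ defines an isomorphism of $U(\mathfrak n)$-modules $K(B)\cong\mathcal C\otimes V$. The transpose of $\operatorname{Ind}(-\boxtimes D)$ becomes the coaction followed by $\chi_D\pi\otimes\mathrm{id}$. The classes $\operatorname{Ind}(N\boxtimes D)$, with $N$ an $R^\lambda$-module, span $G(B)$.*

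*Proof.* Regard $N$ as a $B$-module by Proposition 2.4(b). Lemma 4.2 gives
$$\dim1_u\operatorname{Ind}(N\boxtimes D)=(\chi_D\pi\otimes\chi_N)(\varphi(u)).$$
By Theorem 4.1 and Lemma 3.3, the functionals on the right span the graded dual of $\mathcal C\otimes V$. So $[u]\mapsto\varphi(u)$ is a well-defined surjection from the span of the $[u]$ onto $\mathcal C\otimes V$.

On the other hand, Propositions 2.4(a) and 5.2 give
$$\dim K(B)_\nu\le\dim(\mathcal C\otimes V)_\nu .$$
Hence the $[u]$ span $K(B)$, the map is an isomorphism, and the induced classes span $G(B)$.

The coaction sends $\varphi(u)$ to $\sum f_{u_1}1\otimes\varphi(u_2)$. The sum is over all ways to separate $u$ into two subwords, with the bar in $u_2$. Comparison with Lemma 4.2 identifies the transpose of induction. ∎

### 5.3. Proofs of Theorems A, B and C

Truncation by $1_0$ maps $G(B)$ onto $G(A^\lambda)$ and commutes with induction and restriction. By Propositions 2.3 and 5.3,
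$$\mathcal M:=K(\mathbf H)=K(A^\lambda)$$
is a graded submodule and subcomodule of $\mathcal C\otimes V$. Its space of coinvariants is
$$\mathcal U=\{v\in V\mid1\otimes v\in\mathcal M\},$$
which is an $\mathfrak n^\theta$-submodule of $V$.

**Lemma 5.4.** *We have $\mathcal M\cong U(\mathfrak n)\otimes_{U(\mathfrak n^\theta)}\mathcal U$.*

*Proof.* The tensor identity gives $\mathcal C\otimes V\cong U(\mathfrak n)\otimes_{U(\mathfrak n^\theta)}V$. So $\mathcal M$ contains the module induced from $\mathcal U$, which has the graded dimension of $\mathcal C\otimes\mathcal U$.

Choose a graded projection $\mathcal M\to\mathcal U$. Composing with the coaction gives a comodule map $\mathcal M\to\mathcal C\otimes\mathcal U$ that is injective on coinvariants. An element of least degree in its kernel would be coinvariant, so the map is injective. The dimensions therefore agree. ∎

**Lemma 5.5.** *We have $\mathcal U=\mathcal E(\lambda)$.*

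*Proof.* Lemma 5.4 gives $\mathcal U/\mathfrak n^\theta\mathcal U=\mathcal M/\mathfrak n\mathcal M$. By Proposition 4.3, $\mathcal U$ is generated in degrees involving only fixed letters.

Write $(k,k')$ for the degree with $k$ letters $1$ and $k'$ letters $-1$. The space $V_{(k,k')}$ is one-dimensional if $k\le\lambda(1)$ and $k'\le\lambda(-1)$, and is zero otherwise. Also $\dim\mathcal C_{(k,k')}=1$. Therefore
$$|\operatorname{Irr}A^\lambda_{(k,k')}|=\sum_{l\le k,\ l'\le k'}\dim\mathcal U_{(l,l')}. \tag{5.1}$$
Clearly $v_\lambda\in\mathcal U$. Up to exchanging $1$ and $-1$, four degrees remain to be examined.

*The case $\lambda(1)=1$, degree $(1,0)$.* The algebra is $\Bbbk[x_1]\rtimes\mathbb Z/2$, which has two simple modules. So $f_1v_\lambda\in\mathcal U$.

*The case $\lambda(1)=\lambda(-1)=1$, degree $(1,1)$.* The algebra is Morita equivalent to $\Bbbk[x_1,x_2]\rtimes(\mathbb Z/2)^2$, which has four simple modules. So $f_1f_{-1}v_\lambda\in\mathcal U$.

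*The case $\lambda(1)=2$, degree $(1,0)$.* The algebra is generated by $x_1$ and $x_1s_0$, both of positive degree. It has one simple module, so $f_1v_\lambda\notin\mathcal U$.

*The case $\lambda(1)=2$, degree $(2,0)$.* The algebra $A$ is generated by $x_1,x_2$, $\tau_1$ and $\rho=x_1s_0$. As operators, $\tau_1$ and $\rho$ have degrees $-1$ and $1$. The idempotent $\varepsilon=\tau_1x_1$ projects onto the symmetric polynomials, and $\tau_1\varepsilon=0$. By Proposition 2.2, $\varepsilon A\varepsilon$ is spanned by
$$\tau_1f\varepsilon,\qquad\tau_1f\rho\,\varepsilon,\qquad\tau_1f\tau_1\rho\,\varepsilon,\qquad\tau_1f\rho\tau_1\rho\,\varepsilon\qquad(f\in\Bbbk[x]).$$
The first and third vanish for constant $f$, so $\varepsilon A\varepsilon$ is nonnegatively graded. Hence the symmetric polynomials of degrees 0 and 1 give two one-dimensional subquotient modules. The element $\tau_1\rho\,\varepsilon$ fixes $1$ and negates $x_1+x_2$, so these modules are not isomorphic. By (5.1), $f_1^2v_\lambda\in\mathcal U$.

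Thus $\mathcal U$ is generated by exactly the vectors $v_S$. ∎

Lemmas 5.4 and 5.5 prove Theorem A. Taking graded dimensions and using Lemma 3.1(b) proves Theorem B.

The first assertion of Theorem C follows by truncating the spanning set of Proposition 5.3, since the cyclotomic relation reads $(X_1-a)(X_1-b)=0$. By the same proposition, an element of $\mathcal M$ kills all properly induced classes exactly when it is coinvariant. This proves the second assertion. ∎

## 6. Canonical bases

In this section $\operatorname{char}\Bbbk=0$. We identify the indecomposable projective $B$-modules with a combinatorially defined basis.

### 6.1. The module $\mathbf K_\nu$

Let $(c_{ij})$ be the Cartan matrix of $\mathfrak g$. Given $\mathbf i$, assign degrees to hyperplanes as follows.

| Hyperplane | $t_r=t_s$ | $t_r=-t_s$ | $t_r=0$ | $t_r=1$ | $t_r=-1$ |
|---|---|---|---|---|---|
| Degree | $-c_{i_r,i_s}$ | $-c_{i_r,\theta i_s}$ | $-2\delta_{i_r,\theta i_r}$ | $\lambda(i_r)$ | $\lambda(\theta i_r)$ |

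On the $\mathbb Q(v)$-space with basis the marked words of degree $\nu$, define
$$\big((\mathbf i,m),(\mathbf i',m')\big)=(1-v^2)^{-n}\sum_{w\mathbf i=\mathbf i'}v^{d(w)}. \tag{6.1}$$
Here $d(w)$ is the total degree of the hyperplanes separating $C_m$ from $w^{-1}C_{m'}$.

Put $[k]=(v^k-v^{-k})/(v-v^{-1})$ and $[k]^!_{\mathfrak c}=[2][4]\cdots[2k]$. A *divided word* is obtained from a marked word by choosing disjoint runs of equal letters, none containing the bar, and dividing by $[k]!$ for each run of length $k$. An initial part to the left of the bar, consisting of $k$ letters $1$ followed by $k'$ letters $-1$, may instead be divided by $[k]^!_{\mathfrak c}[k']^!_{\mathfrak c}$.

Let $\mathbf K_\nu$ be the $\mathbb Z[v^{\pm1}]$-span of the divided words, modulo the radical of (6.1).

### 6.2. A geometric realization

We follow the method of [VV11, Sau13, W16], applied to graded pieces of Kato's exotic representation [Ka09].

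Fix $\mathbf i\in I^\nu$. Grade the symplectic space $\mathbb V=\mathbb C^{2n}$ by $I$, placing the vectors of weights $\varepsilon_r$ and $-\varepsilon_r$ in degrees $i_r$ and $\theta i_r$. Let $\mathbb G$ be the group of graded symplectic automorphisms, and put
$$Y=\{\xi\in\operatorname{End}\mathbb V\text{ self-adjoint}\mid\xi\mathbb V_i\subset\mathbb V_{q^{-1}i}\}\oplus\mathbb V_{\theta a}\oplus\mathbb V_{\theta b}.$$

A generic $t\in\mathbb R^n$ determines a Borel subgroup $\mathbb B_t$ and a $\mathbb B_t$-stable subspace $Y_t$. The latter consists of the weights whose value on $t$ is $>0$ in the first summand, and $>-1$ in the other two.

Chambers modulo the Weyl group of $\mathbb G$ correspond to marked words $u$. Let $Z_u=\mathbb G\times^{\mathbb B_t}Y_t$. Let $\mathcal L_u$ be the direct image of $\Bbbk[\dim Z_u]$ under the proper map $Z_u\to Y$.

**Lemma 6.1.** *We have $B_\nu\cong\bigoplus_{u,u'}\operatorname{Ext}^\bullet_{\mathbb G}(\mathcal L_u,\mathcal L_{u'})$. The graded dimension of $1_{u'}B_\nu1_u$ is $(u,u')$.*

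*Proof.* The Ext algebra is the equivariant Borel–Moore homology of the varieties $Z_{u'}\times_YZ_u$ under convolution [CG97, §8.6]. Relative position divides each such variety into affine bundles over the flag variety. So its homology is free over $\Bbbk[x]$ on the classes of their closures.

The space $Y$ has no zero weight. By torus localization, the algebra acts faithfully on $\bigoplus_uH_{\mathbb G}^\bullet(Z_u)=P$. If $t,t'$ represent a relative position, the corresponding class acts with leading coefficient
$$\pm\,\mathrm{eu}\big(Y_{t'}/(Y_t\cap Y_{t'})\big)\Big/\mathrm{eu}\big(\mathfrak b_{t'}/(\mathfrak b_t\cap\mathfrak b_{t'})\big),$$
where $\mathrm{eu}$ is the product of the weights and $\mathfrak b_t=\operatorname{Lie}\mathbb B_t$.

Pullback and pushforward across one wall give the crossings of §2.2, up to sign. So $B_\nu$ is contained in the Ext algebra. A minimal gallery crosses each separating hyperplane once, and hence has the displayed leading coefficient. This gives equality.

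The shifts by $\dim Z_u$ give each crossing the degree in the table, while $\deg x_r=2$. Proposition 2.2 now gives (6.1). ∎

**Lemma 6.2.** *The Grothendieck group of graded projective $B_\nu$-modules is spanned over $\mathbb Z[v^{\pm1}]$ by the divided words, where $u$ stands for $B_\nu1_u$.*

*Proof.* Divided words are classes of projectives, cut out by primitive idempotents of nil-Hecke algebras of types A and C.

Consider $A^0_\nu$ first. If all letters are fixed, the proof of Lemma 5.1(a) shows that its indecomposable projective is a divided word. Otherwise restriction is injective modulo every maximal ideal of $\mathbb Z[v^{\pm1}]$, by Proposition 4.3. So its transpose, induction of projectives, is onto. Theorem 4.1 and induction on $\nu$ give the result for $A^0$.

For $B$, induce indecomposable projectives from the algebras $A^0\otimes R$ at mark $m$, as in the proof of Proposition 2.4(a). The projective cover of a simple module with largest mark $m$ occurs once in one of them. The other summands belong to larger marks. Descending induction on $m$ completes the proof. ∎

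### 6.3. Characters of simple modules

**Theorem 6.3.** *The module $\mathbf K_\nu$ has an involution fixing all words and sending $v$ to $v^{-1}$. It has a unique basis $\mathfrak B_\nu$ such that*
$$\overline\beta=\beta,\qquad(\beta,\beta')\in\delta_{\beta\beta'}+v\mathbb Z[[v]],\qquad u=\sum_\beta c_{u,\beta}(v)\,\beta\ \text{ with }c_{u,\beta}\in\mathbb N[v^{\pm1}]$$
*for all marked words $u$.*

*The simple $\mathbf H_n$-modules with central character $\nu$ are indexed by those $\beta$ for which some $c_{(\mathbf i,0),\beta}$ is nonzero. The generalized weight space of weight $\mathbf i$ in the module indexed by $\beta$ has dimension $c_{(\mathbf i,0),\beta}(1)$.*

*Proof.* By the decomposition theorem, $\mathcal L_u$ is a sum of shifts of simple perverse sheaves $\beta$, with graded multiplicities $c_{u,\beta}$. By Lemma 6.1, these sheaves index the indecomposable projective $B_\nu$-modules. The corresponding simple modules satisfy $\dim1_uL_\beta=c_{u,\beta}(1)$.

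Each $\mathcal L_u$ is Verdier self-dual. Hence $\beta$ and its dual index simple modules with the same character. Characters of simple $B$-modules are independent by Proposition 5.3, so $\beta$ is self-dual.

Simple perverse sheaves have no negative Ext groups, and $\dim\operatorname{Hom}(\beta,\beta')=\delta_{\beta\beta'}$. So their classes are almost orthonormal, and the form is nondegenerate on their span. By Lemma 6.2 that span is $\mathbf K_\nu$. This proves existence.

Let $y=\sum y_\beta\beta$ be bar-invariant with $(y,y)\in1+v\mathbb Z[[v]]$. The lowest coefficient of $(y,y)$ is a sum of squares. It follows that the $y_\beta$ are integers with $\sum y_\beta^2=1$. Thus $y=\pm\beta$ for some $\beta$, and positivity of the $c_{u,\beta}$ fixes the sign. This proves uniqueness.

Finally, the simple $A^\lambda_\nu$-modules are the nonzero $1_0L_\beta$. Proposition 2.3 completes the proof. ∎

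## 7. Variants and an example

### 7.1. Type D

For $(a,b)=(1,-1)$ we have $T_0=s_0$ and $\mathbf H_n=\mathbf H_n^D\rtimes\langle T_0\rangle$, where $\mathbf H_n^D$ is the affine Hecke algebra of $\mathrm{SO}_{2n}$. Write $N_\nu=N_\nu^++N_\nu^-$, separating the summands of $\mathcal E(\lambda)$ with $|S|$ even and odd.

**Corollary 7.1.** *For $n\geq1$, the number of simple $\mathbf H_n^D$-modules with weights in $I^\nu$ is $2N^+_\nu-N^-_\nu$.*

*Proof.* The automorphism $T_0\mapsto-T_0$ commutes with induction and restriction. So it acts on the line through each $v_S$ by a sign. It fixes no simple module in the first two cases of Lemma 5.5, so its trace in those degrees is zero. This forces the sign to be $(-1)^{|S|}$.

It therefore exchanges $N_\nu^-$ pairs of simple modules and fixes $N_\nu^+-N_\nu^-$ others. Clifford theory gives the formula. ∎

### 7.2. Modular representations of $p$-adic groups

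Let $F$ be a non-archimedean local field with residue field of order $q$, and suppose that $q(q^2-1)\ne0$ in $\Bbbk$. An Iwahori subgroup of a split group then has invertible pro-order. So the irreducible smooth representations with Iwahori-fixed vectors correspond to the simple modules of the Iwahori–Hecke algebra [Vi96, I.6].

**Corollary 7.2.** *Theorem B counts these representations, for each central character of the Hecke algebra, for $\mathrm{Sp}_{2n}(F)$ with $(a,b)=(q,-1)$ and for $\mathrm{SO}_{2n+1}(F)$ with $(a,b)=(q^{1/2},-q^{1/2})$. Corollary 7.1 counts those of $\mathrm{SO}_{2n}(F)$ with weights in $I^\nu$.*

### 7.3. An example

Take $\mathrm{Sp}_{2n}$ with $e=3$, and central characters with letters in $\{1,q,q^2\}$. These include that of the trivial representation. Put $y=t^{\bar1}$, $z=t^{\bar q}$ and $p=yz^2$.

The relevant summand of $\mathfrak k$ is $\widehat{\mathfrak{sl}}_2$, with simple roots of degrees $z$ and $yz$. The highest weight takes the value 2 on both simple coroots. So its character is $\prod_{\alpha>0}(1-t^{3\alpha})/(1-t^\alpha)$, and Theorem B gives
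$$\sum_\nu N_\nu t^\nu=\prod_{k\ge0}\frac{(1-z^3p^{3k})(1-y^3z^3p^{3k})(1-p^{3k+3})}{(1-yp^k)(1-z^2p^k)(1-zp^k)^2(1-yzp^k)^2(1-p^{k+1})^2}.$$
The coefficient of $z$ is 2, accounting for the trivial and Steinberg modules in rank one. The coefficients of $yz$ and of $z^2$ are both 4.
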